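\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Not}[equation]{Notation}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\End}{\operatorname{End}}
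\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\lr}[1]{\langle{#1}\rangle}

\begin{document}
\title[Conductors and non-existence]{Counting abelian varieties over $\Q$ and non-existence for almost all conductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count abelian varieties over $\Q$ by conductor, assuming Vojta's truncated inequality for rational points, a proof of which has recently been announced.

In every dimension $g$, the number of isogeny classes of conductor at most $X$ is $X^{5/6+o(1)}$, just as for elliptic curves, and $O(N^\eps)$ classes have a given conductor $N$. Thus almost no integer, and almost no prime, is the conductor of a $g$-dimensional abelian variety. For geometrically simple surfaces, which include the favorable surfaces of Brumer and Kramer, the exponent lies between $7/10$ and $4/5$.

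The exponent $5/6$ comes from an unconditional positivity theorem for families of abelian varieties with level $6$ structure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A_{/\Q}$ be an abelian variety of dimension $g$ and conductor $N$. Little is known about which $N$ occur. Brumer and Kramer \cite{BK} study {\em favorable} abelian surfaces, which have prime conductor and a $2$-division field of a prescribed kind. They show that such a surface forces a certain ray class extension to exist, and under GRH they exclude $311$ primes in this way. They also explain why their test is often inconclusive. Booker and Sutherland \cite{BoS} list all surfaces with $N\le1500$, assuming modularity and GRH. Both methods treat one $N$ at a time. We ask instead how many $N\le X$ occur in a given dimension.

For $g=1$, the expected number of curves is about $X^{5/6}$ \cite{BM,Wa}, and the unconditional upper bound is $X^{1+\eps}$ \cite{DK}. Chan and Koymans \cite{CK} count elliptic curves by discriminant under the $abc$ conjecture. Jeong, Oh and Park \cite{JOP} count them by conductor under the hypothesis below. For $g\ge2$, we know of no earlier proof, even a conditional one, that the conductors have density zero.

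\begin{Def}[{\cite[Conj.~2.3]{Vo}}] \label{V}
Let $Y$ be a smooth projective variety over a number field $k$, with a normal crossings divisor $D$ and an ample height $h$. Fix an integral model. For $x$ in $(Y-D)(k)$, let $[k\!:\!\Q]\,r_D(x)$ be the sum of $\log N\mathfrak p$ over the primes $\mathfrak p$ at which $x$ meets $D$. {\em Hypothesis} (V) asserts that, for all such data and all $\eps>0$,
$$
h_{K_Y+D}(x)\le r_D(x)+\eps h(x)+O(1)
$$
for the $k$-points $x$ of a dense open subset of $Y$.
\end{Def}

OpenAI has announced a proof of (V), as reported in \cite[Thm.~2.2]{JOP}. We have not examined that proof. We assume (V) in \S\S\ref{count}--\ref{global}, and all our arithmetic results depend on it.

Theorem \ref{main} contains our conclusions. For every $g$, there are $X^{5/6+o(1)}$ isogeny classes of conductor at most $X$, with no restriction on polarization, endomorphisms or reduction type. Only $O(N^\eps)$ classes have good reduction outside $N$, as Brumer and Silverman \cite{BrS} expected for $g=1$. Geometrically simple surfaces contribute $O(X^{4/5+\eps})$ classes, so almost no prime is the conductor of an abelian surface (Corollary \ref{primes}).

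The difficulty in higher dimension is that abelian varieties might accumulate on any subvariety of any moduli space. In \S\ref{positivity}, we prove one inequality that holds on all of them. It combines the iterated Higgs field of Viehweg and Zuo \cite{VZ}, the Jost--Zuo bound by toric ranks \cite{JZ}, the averaging of theta functions as in \cite{dJS}, and the foliation theorem of Campana and P\u{a}un \cite{CP}.

In \S\ref{count}, we turn (V) into an upper bound of Batyrev--Manin type. It serves only as a tool, and we include a proof because we know no reference for the form needed. McKinnon \cite{Mc} obtained such a bound for K3 surfaces. The idea of counting by applying (V) to many nearby points at once is from \cite{JOP}, and Lemma \ref{small} is an analogue of Pasten's small derivations \cite{Pa}. Twists and polarizations are controlled in \S\ref{twists}, and the count is completed in \S\ref{global}.

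\section{A positivity result} \label{positivity}

\subsection{Review}
A {\em pair} $(S,E)$ is a smooth projective variety $S$ together with a reduced divisor $E$ whose components are smooth and cross normally. In this section, pairs are complex.

A real curve class $\alpha$ is {\em movable} if it is non-negative on effective divisors. A divisor is {\em pseudo-effective} exactly when it is non-negative on all movable classes. The slope $\mu=\alpha\cdot c_1/{\rm rank}$ gives Harder--Narasimhan filtrations, and $\mu_{\max}$ and $\mu_{\min}$ are additive on tensor products \cite{GKP}. The {\em positive part} of a torsion-free sheaf is the largest step of its filtration with $\mu_{\min}>0$, or $0$ if there is none. The quotient by it has $\mu_{\max}\le0$.

\begin{prop}[{\cite[Thms.~1.1, 1.4]{CP}}] \label{CP}
Let $\cP$ be the positive part of $T_S(-\log E)$ for a movable class. There is a dominant rational map $f$ on $S$, with connected general fiber, whose relative tangent sheaf agrees generically with $\cP$. If $f$ is a morphism and $\cP\ne0$, then $K_S+E$ is not pseudo-effective on a general fiber.
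\end{prop}

Let $\cA$ be a polarized abelian scheme of dimension $g$ over $S-E$, with unipotent local monodromy. Unipotence is automatic if $\cA$ has a full level $n$ structure with $n\ge3$. Then $\cA$ extends to a semi-abelian scheme over $S$ \cite[V.6.7]{FC}. Let $\cV$ be its Hodge bundle and $\lambda=\det\cV$. The Kodaira--Spencer map
$$
\theta\!:\,\cV\to\cV^\vee\otimes\Omega^1_S(\log E)
$$
is symmetric and defines a Higgs field on $\cH=\cV\oplus\cV^\vee$.

\begin{Not} \label{not}
Let $\Lambda$ be the first homology of a fiber, $\lr{\,,\,}$ its Riemann form and $\Lambda^\vee\supseteq\Lambda$ the dual lattice. The {\em exponent} $\delta$ of the polarization is the exponent of $\Lambda^\vee/\Lambda$.

Write the monodromy around a component $\Gamma$ of $E$ as $1+N_\Gamma$. The rank of $N_\Gamma$ is the toric rank along $\Gamma$, and it bounds the rank of the residue of $\theta$. Put $E=E_0+E_1+E_2$, where this rank is $0$, $1$ and at least $2$, respectively.

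For $\Gamma$ in $E_1$, write $N_\Gamma\Lambda=n_\Gamma\Z w$ with $w$ primitive in $\Lambda$ and $n_\Gamma>0$. A full level $n$ structure forces $n\mid n_\Gamma$.
\end{Not}

We use two known consequences of the curvature of the Hodge metric.
\begin{enumerate}[(H1)]
\item The kernel of the Higgs field on any tensor power of $\cH$ has $\mu_{\max}\le0$ for every movable class \cite{Zu,PW}.
\item If the moduli map of $\cA$ is generically finite, then $K_S+E_1+E_2$ is big \cite{Zu,BC}.
\end{enumerate}

\begin{theo} \label{pos}
Suppose that $\cA$ has generically finite moduli map, squarefree exponent $\delta$ and a full level $n$ structure. Then $K_S+E_2$ is pseudo-effective in each of the following cases:
\begin{enumerate}[{\rm i)}]
\item $n=6$;
\item $n=5$, $g=2$, the polarization has type $(1,\delta)$ and some fiber is simple.
\end{enumerate}
\end{theo}

The level in (i) cannot be lowered, since the modular curve $X(5)$ is rational. The Theorem follows from Lemma \ref{slope} and Proposition \ref{higgs}.

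\subsection{The Hodge class}
We recall Zarhin's construction. Let $u$ be the $4\times4$ matrix of multiplication by an integer quaternion of norm $-1$ modulo $\delta$. For $c\mid\delta$, put
\begin{equation} \label{zar}
\begin{aligned}
L_c(u)&=c\Z^8+\{(y,uy)\mid y\in\Z^4\},\\
M(u)&=\Lambda^8+\{(y,uy)\mid y\in(\Lambda^\vee)^4\}.
\end{aligned}
\end{equation}
The sum of the eight Riemann forms is integral on $M(u)$, and it is unimodular by comparison of indices. So $M(u)$ defines a principally polarized quotient of $\cA^8$. The map $(y,y')\mapsto(y,y'-uy)$ identifies this quotient with $(\cA^\vee)^4\times\cA^4$.

\begin{lem} \label{slope}
In both cases of Theorem {\rm \ref{pos}}, $2\lambda-E_1$ is pseudo-effective.
\end{lem}

\begin{proof}
For $\Gamma$ in $E_1$, define $c\mid\delta$ by $\Lambda^\vee\cap\Q w=\Z w/c$. Then $\lr{\Lambda,w}=c\Z$ and $\lr{\Lambda^\vee,w}=\Z$. Hence the monodromy form is
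\begin{equation} \label{form}
q_\Gamma(y)=|\lr{y,N_\Gamma y}|=\frac{n_\Gamma}{c}\lr{y,w}^2.
\end{equation}

{\em Case} (i). First consider any principally polarized family, of dimension $g'$, with lattice $M$, Hodge class $\lambda'$ and monodromy forms $q_\Gamma$. Let $I(q)$ be the mean of $\min_{\ell\in M}q(a+\ell)$ over $a$ in $M_\R/M$. We claim that
\begin{equation} \label{theta}
\lambda'-\textstyle\sum_\Gamma I(q_\Gamma)\,\Gamma\quad\text{is pseudo-effective.}
\end{equation}
For even $m$, take the theta constants $\vartheta[a,b]$, with $a,b$ in $(\frac1m\Z/\Z)^{g'}$, that do not vanish identically on the family. Their number $\nu$ is $(1-o(1))m^{2g'}$ as $m\to\infty$, because a theta divisor is closed of measure zero. Monodromy permutes them up to roots of unity and the automorphy factor. So a power of their product is a non-zero section of the same power of $\frac\nu2\lambda'$.

Near a general point of $\Gamma=\{z=0\}$, the period matrix in a suitable symplectic basis is $q_\Gamma\log z/2\pi i$ plus a holomorphic matrix. The theta series shows that $\vartheta[a,b]$ vanishes to order at least $\frac12\min_\ell q_\Gamma(a+\ell)$. Sum over the characteristics, divide by $\nu/2$ and let $m\to\infty$ to get \eqref{theta}.

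Now take $M=M(u)$, where the quaternion has norm exactly $\delta-1$. Then $\lambda'=8\lambda$. For $\Gamma$ in $E_1$, pairing with $w$ maps $M(u)$ onto $L_c(u)$. By \eqref{form}, the monodromy form is $n_\Gamma$ times the form $|y|^2/c$ on $L_c(u)$. This last form is integral and unimodular, and it represents $c$ and $\delta/c$. One of these is odd, since $\delta$ is squarefree. An odd definite unimodular lattice of rank $8$ is isometric to $\Z^8$, so $I(q_\Gamma)=8n_\Gamma/12\ge4$. Thus $8\lambda-4E_1$ is pseudo-effective.

{\em Case} (ii). There are $\sigma=\prod_{p\mid\delta}(p+1)$ lattices $M$ between $\Lambda$ and $\Lambda^\vee$ with $[M:\Lambda]=\delta$, and each is unimodular. Evaluate Igusa's cusp form $\chi_{10}$ on each of them and multiply. This gives a section of $10\sigma\lambda$. It is non-zero, since $\chi_{10}$ vanishes only on products of elliptic curves.

Let $\Gamma$ be in $E_1$ and write $\lr{M,w}=\kappa\Z$, so that $\kappa\mid c$. By \eqref{form}, the factor belonging to $M$ vanishes along $\Gamma$ to order at least $n_\Gamma\kappa^2/c$. A prime $p\mid c$ divides $\kappa$ exactly when $w/p$ is in $M$, and this holds for one of the $p+1$ choices at $p$. So the mean of $\kappa^2/c$ is $\prod_{p\mid c}(p+p\cdot p^{-1})/(p+1)=1$. Since $n_\Gamma\ge5$, the class $10\lambda-5E_1$ is pseudo-effective.
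\end{proof}

\subsection{The Higgs field}
For the induction below, we allow components of any toric rank in $E_2$.

\begin{prop} \label{higgs}
If the moduli map is generically finite and $2\lambda-E_1$ is pseudo-effective, then $K_S+E_2$ is pseudo-effective.
\end{prop}

\begin{proof}
We use induction on $\dim S$, the case of a point being trivial. Suppose that $\alpha\cdot(K_S+E_2)<0$ for a movable class $\alpha$. Then the positive part $\cP$ of $T_S(-\log E_2)$ is non-zero. Let $f$ be as in Proposition \ref{CP}.

Suppose first that $f$ is not constant. Blow up so that $f$ is a morphism, keeping normal crossings, and put all exceptional divisors into $E_2$. They have degree zero on the pull-back of $\alpha$, so $\cP$ is generically unchanged. Our hypotheses hold on the new model and on a very general fiber of $f$. By induction, $K_S+E_2$ is pseudo-effective on that fiber, contrary to Proposition \ref{CP}. Hence $f$ is constant, which means that
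\begin{equation} \label{neg}
\mu_{\max}(\Omega)<0,\qquad\text{where }\Omega=\Omega^1_S(\log E_2).
\end{equation}

For a tangent vector $\xi$, view $\theta_\xi$ as a symmetric form on $\cV$. Let $r\ge1$ be its rank for generic $\xi$. The $r\times r$ minors give a non-zero map
$$
\Phi\!:\,\lambda^{2}\to(\textstyle\bigwedge^{g-r}\cV)^{\otimes2}\otimes\Sym^r\Omega^1_S(\log E).
$$
For generic $\xi$, the image of $\Phi_\xi$ is $(\det\ker\theta_\xi)^{\otimes2}$. Regard $(\bigwedge^{g-r}\cV)^{\otimes2}$ as a subsheaf of $\cH^{\otimes2(g-r)}$, with Higgs field $\Theta$. Let $s\ge0$ be maximal with $\Theta^s\Phi\ne0$. Then $\Theta^s\Phi$ maps $\lambda^2$ to $\cN\otimes\Omega^1_S(\log E)^{\otimes(r+s)}$, where $\cN=\ker\Theta$.

We claim that $\Theta^s\Phi$, viewed as a tensor in ordinary $1$-forms, has at most a simple pole along a component $\Gamma=\{z=0\}$ of $E_1$. Work over the local ring of $\Gamma$, with a basis $\partial_i$ of regular vector fields. Adjoin indeterminates $\xi_i$, localize at $(z)$ and put $\xi=\sum\xi_i\partial_i$. We have
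$$
\theta=\beta\,(v\otimes v)\,dz/z+\theta',
$$
with $\beta$ a regular function, $v$ a section of $\cV^\vee$ and $\theta'$ regular. The polar term has rank at most one, so $\Phi_\xi$ has at most a simple pole.

Let $\cK=\ker\theta_\xi$, a saturated submodule. Differentiating $\theta_\xi(a,b)=0$ with respect to $\xi_i$, for $a,b$ in $\cK$, gives $\theta_{\partial_i}(a,b)=0$. So $\beta\,v(a)^2\equiv0\pmod z$, and therefore $\theta(a)$ has no pole for $a$ in $\cK$. Now $\Phi_\xi$ is a scalar with at most a simple pole, times a tensor in $\cK^{\otimes2(g-r)}$. In each term of $\Theta^s$, the map $\theta$ acts at most once on each factor, so no further pole arises. This proves the claim.

There is no pole along $E_0$. We obtain a non-zero map
$$
\lambda^2(-E_1)\to\cN\otimes\Omega^{\otimes(r+s)}.
$$
By (H1) and \eqref{neg}, $\alpha\cdot(2\lambda-E_1)<0$, a contradiction.
\end{proof}

\section{Preliminaries on heights and lattices} \label{prelim}

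From now on, pairs are defined over $\Q$ unless stated otherwise. We write $h$ for an ample logarithmic height and $h_M$ for a height attached to a class $M$. A statement holds at {\em general} points if it holds on a dense open subset, which may depend on $\eps$. Implied constants depend on $g$, $\eps$ and the varieties involved.

At general points, $h_M\ge-\eps h-O(1)$ if $M$ is pseudo-effective, and $h\ll1+h_M$ if $M$ is big. Suppose that $M$ is metrized and that $\omega$ is a non-zero vector in its fiber at an algebraic point $P$. Then $h_M(P)$ is the sum of $-\log\|\omega\|_v$ over the places $v$ of $\Q$, each term being averaged over the conjugates of $P$.

\begin{Not} \label{cost}
For a pair $(Y,D)$ and a rational point $x$ off $D$, put
$$
c_D(x)=r_D(x)-h_{K_Y+D}(x).
$$
Thus (V) says that $c_D\ge-\eps h-O(1)$ at general points. Since $r_{D'}\le h_{D'}+O(1)$ off any effective divisor $D'$, enlarging $D$ increases $c_D$ by at most $O(1)$.
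\end{Not}

Let $\tilde U\to Y-D$ be finite \'etale. By Abhyankar's lemma, the normalization of $Y$ in $\tilde U$ is toroidal. A toroidal resolution gives a pair $(S,E)$, possibly disconnected and defined over a fixed number field. It satisfies $S-E=\tilde U$, and $K_S+E$ is the pull-back of $K_Y+D$. We call it a {\em log cover}. If $P$ lies over $x$, then
\begin{equation} \label{crepant}
h_{K_Y+D}(x)=h_{K_S+E}(P)+O(1).
\end{equation}
For $p$ outside a fixed finite set, $x$ meets $D$ at $p$ if and only if $P$ meets $E$ at every place over $p$. If $P$ meets a divisor $E'\le E$ at every place over $p$, and the field of $P$ has ramification indices at most $e$ there, then $p$ contributes at least $\frac1e\log p$ to $h_{E'}(P)$.

We also need three standard facts from the geometry of numbers. Let $T$ be a Euclidean lattice of rank $d$.
\begin{enumerate}[(L1)]
\item If $T$ has $d$ independent vectors of norm at most $\rho$, then $\covol T\le\rho^d$ and $T$ has $O_d(\rho^d/\covol T)$ vectors of norm at most $\rho$.
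\item Otherwise, there is a non-zero $\varphi\!:T\to\Z$ with $|\varphi(\xi)|\ll_d\|\xi\|/\rho$.
\item A system of $s$ homogeneous linear equations in $r>s$ unknowns, with integer coefficients bounded by $B$, has a non-zero integer solution bounded by $(rB)^{s/(r-s)}$.
\end{enumerate}

\section{Counting rational points} \label{count}

\subsection{Small tangent vectors}
Let $V$ be a smooth irreducible locally closed subvariety of $\Gm^k$ over $\Q$, of dimension $d$. An {\em integer point} is a point $x$ of $V$ whose coordinates are non-zero integers. Put $h(x)=\sum\log|x_i|$. Let $T_x\subseteq\Z^k$ be the lattice of integer vectors tangent to $V$ at $x$, with the norm
$$
\|\xi\|^2=\textstyle\sum(\xi_i/x_i)^2.
$$

\begin{lem} \label{small}
Let $\eps>0$. At a general integer point $x$, the lattice $T_x$ has $d$ independent vectors of norm at most $e^{\eps h(x)}$.
\end{lem}

\begin{proof}
If not, the assertion fails along a {\em generic} sequence of integer points $x$, that is, one with only finitely many terms in each proper closed subset. In particular, $h(x)\to\infty$. Choose a smooth projective compactification $W_0$ of $V$ on which the $x_i$ are morphisms to $\PP^1$ and the union $D_0$ of their polar divisors has normal crossings. Every height on $W_0$ is $O(h(x))$ along the sequence.

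By (L2), there is a non-zero $\varphi\!:T_x\to\Z$ with $|\varphi(\xi)|\ll e^{-\eps h(x)}\|\xi\|$. View $\varphi$ in the fiber of $\Omega^1(\log D_0)$ at $x$. Since $T_x$ is a direct summand of $\Z^k$, the form $\varphi$ is an integer combination of the $dx_i$. So its $p$-adic norm is bounded for each $p$, and is at most $1$ outside a fixed finite set of primes. The forms $dx_i/x_i$ are bounded sections of $\Omega^1(\log D_0)$ on the compact set where all $|x_i|\ge1$. So the real norm of $\varphi$ is $O(e^{-\eps h(x)})$.

Let $y=[\varphi]$ in the bundle of lines in $\Omega^1(\log D_0)$, and let $\cL$ be the tautological line bundle. We have shown that
$$
h_\cL(y)\ge\eps h(x)-O(1).
$$
Since $\cL^{-1}$ is relatively ample, every height of $y$ is $O(h(x))$. After passing to a subsequence, the points $y$ are generic in a subvariety dominating $W_0$. Let $W$ be a resolution of it on which the reduced preimage $D$ of $D_0$ has normal crossings. The points $y$ are $D$-integral, and there is a non-zero map $\cL\to\Omega^1_W(\log D)$.

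Fix a non-principal ultrafilter and put $\alpha(M)=\lim h_M(y)/h(x)$, for $M$ a line bundle on any birational model of $W_{\overline\Q}$. This is non-negative on pseudo-effective classes, and so vanishes on numerically trivial ones. It is therefore a Galois invariant movable class, with $\alpha(\cL)>0$.

Let $\cP$ be the positive part of $T_W(-\log D)$ and $\cQ$ the quotient. The non-zero map $T_W(-\log D)\to\cL^{-1}$ kills $\cP$. So $\cQ$ has a quotient of negative degree. As $\mu_{\max}(\cQ)\le0$, the line bundle $\cM=(\det\cQ)^{-1}$ satisfies
\begin{equation} \label{Mpos}
\alpha(\cM)>0.
\end{equation}
Let $f\!:W\dashrightarrow B$ be given by Proposition \ref{CP}. It is defined over $\Q$, by uniqueness of $\cP$. If $b=\dim B$, we have a map $\cM\to\Omega^b_W(\log D)$ whose image is generically $f^*K_B$.

By weak toroidalization \cite[Thm.~1.1]{ADK}, we may replace $W$ and $B$ by birational models, $D$ by its reduced preimage and $\cM$ by its pull-back, so that $f$ is a toroidal morphism of pairs $(W,E)\to(B,E_B)$ with $D\le E$. Then $f^*\Omega^1_B(\log E_B)$ is a subbundle of $\Omega^1_W(\log E)$. Hence
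$$
\cM=f^*(K_B+E_B)-R\qquad\text{with }R\ge0.
$$
Let $R_0$ be the sum of the components of $f^{-1}(E_B)$ that are not in $D$. Along such a component, the pull-back of $d\log$ of a local equation of $E_B$ has non-zero residue. So a local generator of $f^*(K_B+E_B)$ has a pole there, while sections of $\cM$ do not. Thus $R\ge R_0$.

Since $y$ is $D$-integral, it meets $R_0$ at every large prime at which $f(y)$ meets $E_B$. So $r_{E_B}(f(y))\le h_{R_0}(y)+O(1)$. Applying (V) to $(B,E_B)$ gives
$$
\alpha(f^*(K_B+E_B))\le\alpha(R_0)\le\alpha(R),
$$
contrary to \eqref{Mpos}.
\end{proof}

\subsection{Integer points}

\begin{prop} \label{integer}
Let $\eps>0$. There is a dense open subset of $V$ in which the number of integer points with $h(x)\le H$ and $\covol T_x\ge e^{-t}$ is $O(e^{t+\eps H})$, uniformly for $H\ge1$ and $t\in\R$.
\end{prop}

\begin{proof}
For $d=0$ we have $\covol T_x=1$ and there is nothing to prove. For $d\ge1$, put $\eta=\eps/d$ and take the open set given by Lemma \ref{small} for $\eta$. Call a vector {\em short} if its norm is at most $e^{\eta H}$. By (L1), we may assume that $t\ge-\eps H$. We may also assume that $t\le kH$, since there are only $O(e^{kH})$ integer points with $h(x)\le H$.

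By (L1) again, there is a prime $q\asymp e^{t+\eps H}$ such that, for each point $x$ counted, $T_x$ has fewer than $q/2$ short vectors. No non-zero short vector $\xi$ is divisible by $q$ in $\Z^k$, for otherwise the $q$ vectors $j\xi/q$ with $0\le j<q$ would be short.

For $c$ in $\{1,\dots,q\}^k$, call $x$ {\em good} if $c\cdot\xi\not\equiv0\pmod q$ for all non-zero short $\xi$ in $T_x$. Each $x$ is good for at least half of the vectors $c$. So for some $c$, at least half of the points are good.

Suppose that the Proposition is false. Then there is a sequence of pairs $(H,t)$, necessarily with $H\to\infty$, along which the number of points divided by $q$ tends to infinity. By the pigeonhole principle, we can choose integers $z$ so that the sets $\mathcal C$ of good points with $c\cdot x\equiv z\pmod q$ have size tending to infinity. Choose $z$ negative and so large that $u=(c\cdot x-z)/q$ is positive on $\mathcal C$. We can do this with $c$, $q$ and $|z|$ all bounded by $e^{C_1H}$, where $C_1$ depends only on $k$ and $\eps$.

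Fix a large integer $n$. An ultraproduct of the sets $\mathcal C$ is uncountable, while the algebraic closure of a finitely generated field is countable. So we can successively choose elements $x^{(1)},\dots,x^{(n)}$ of the ultraproduct, none of which is algebraic over the preceding ones. Consider the tuple
$$
y=(c,q,z,x^{(1)},u_1,\dots,x^{(n)},u_n),\qquad c\cdot x^{(i)}=z+qu_i.
$$
It is a generic point of an irreducible variety $V_n$ over $\Q$ of dimension $r\ge n$. By {\L}o\'s's theorem, the integer tuples representing $y$ lie in any given dense open subset of $V_n$, for almost all indices. They satisfy $h(y)\ll_nH$.

By Lemma \ref{small} for $V_n$, the lattice $T_y$ has $r$ independent vectors of norm at most $e^{\eta H/2}$. Their first $k+2$ coordinates are bounded by $e^{(C_1+\eta)H}$. Take $n$ large in terms of $k$ and $\eps$. For large $H$, (L3) gives a non-zero short vector $\xi$ in $T_y$ whose first $k+2$ coordinates vanish.

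Let $\xi^{(i)}$ and $\xi_{u_i}$ be the components of $\xi$ belonging to $x^{(i)}$ and $u_i$. Then $\xi^{(i)}$ is a short vector in $T_{x^{(i)}}$. Differentiating the equation for $u_i$ gives
$$
c\cdot\xi^{(i)}=q\,\xi_{u_i}.
$$
Since $x^{(i)}$ is good, $\xi^{(i)}=0$, and then $\xi_{u_i}=0$. Thus $\xi=0$, a contradiction.
\end{proof}

\subsection{Points meeting a divisor}

\begin{prop} \label{rational}
Let $(Y,D)$ be a pair and $\eps>0$. There is a dense open subset of $Y$ in which the number of rational points with $h(x)\le H$ and $c_D(x)\le t$ is $O(e^{t+\eps H})$, uniformly for $H\ge1$ and $t\in\R$.
\end{prop}

\begin{proof}
By Notation \ref{cost}, we may enlarge $D$. Choose a very ample $L$ with $L+D_j$ very ample for each component $D_j$. Add to $D$ many general members of $|L|$ and of each $|L+D_j|$. Ratios of the corresponding sections give units $z_1,\dots,z_m$ on $U=Y-D$. They embed $U$ in $\Gm^m$, and their logarithmic differentials generate $\Omega^1_Y(\log D)$ everywhere.

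For a smooth rational point $x$ of a subvariety of a torus, let $\Lambda_x$ be the lattice of integer vectors in the tangent space, written in the coordinates $dz_j/z_j$. Give it the standard norm. The maximal minors of the $dz_j/z_j$ generate $K_Y+D$. So for $x$ in $U(\Q)$,
\begin{equation} \label{gauss}
h_{K_Y+D}(x)=\log\covol\Lambda_x+O(1).
\end{equation}

Fix a large odd integer $C$. For each prime $p$, write the vector $(\ord_pz_j(x))_j$ as $Cf_p+e_p$, where the entries of $e_p$ are less than $C/2$ in absolute value. For each such vector $e\ne0$, let $a_e$ be the product of the primes with $e_p=e$. Then
\begin{equation} \label{mono}
z_j(x)=(b_j/b_j')^C\prod\nolimits_ea_e^{e_j}
\end{equation}
with coprime integers $b_j$ and $b_j'$. The $j$th entry of $f_p$ is at most $2|\ord_pz_j(x)|/C$ in absolute value. Hence the integer point $y=(a_e,b_j,b_j')$ satisfies
\begin{equation} \label{hy}
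h(y)\le r_D(x)+C_2H/C+O(1),
\end{equation}
with $C_2$ independent of $C$. In particular, $h(y)\ll H$. Also, $y$ determines $x$.

Let $\psi$ be the homomorphism of tori given by \eqref{mono}. By Noetherian induction and generic smoothness, $\psi^{-1}(U)$ is a finite union of smooth irreducible strata $V$ with two properties. The bound of Proposition \ref{integer} holds on all of $V$, and $\psi\!:V\to U$ is either smooth or not dominant. Remove from $U$ the closures of the non-dominant images.

For the remaining points, a fixed integer matrix maps $\Lambda_y$ onto a subgroup of finite index in $\Lambda_x$. So $\covol\Lambda_x\ll\covol\Lambda_y$. In the coordinates $\xi_i/y_i$, the lattice $T_y$ contains $\Lambda_y$ with index at most $\prod|y_i|=e^{h(y)}$. By \eqref{gauss} and \eqref{hy},
$$
-\log\covol T_y\le c_D(x)+C_2H/C+O(1).
$$
Take $C>2C_2/\eps$ and apply Proposition \ref{integer} with a sufficiently small $\eps$.
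\end{proof}

\section{Twists and polarizations} \label{twists}

\subsection{Division fields}
The next lemma is a weak form of Malle's conjecture. The passage from rational points on quotient varieties to number fields goes back to Yasuda \cite{Ya}; see also \cite{ESZ}.

\begin{lem} \label{fields}
For a finite group $G$, there are $O(R^\eps)$ continuous homomorphisms $G_\Q\to G$ unramified at the primes not dividing $R$.
\end{lem}

\begin{proof}
It suffices to show, for every $m$, that $O(R^{1+\eps})$ \'etale algebras $K$ of degree $m$ are unramified outside $R$. Indeed, apply this to products of $j$ fields of a given degree. The number of such fields is then $O(R^{(1+\eps)/j})$ for every $j$.

We may assume that $R$ is large, by Hermite's theorem. We may also fix $\Delta=|{\rm disc}\,K|$, since it takes $O(R^\eps)$ values, each of size $O(R^m)$.

A {\em resolvent} of $(v_1,\dots,v_m)$ is a sum $\sum_{i=0}^{e-1}\zeta^iv_{j_i}$, where $e\ge1$, $\zeta^e=1$ and the $j_i$ are distinct. Let $\tilde U$ be the set where no resolvent vanishes. Its quotient $U$ by the symmetric group is an open set of separable monic polynomials. Write $U=Y-D$ for a pair with $Y$ dominating $\PP^m=\Sym^m\PP^1$, and let $(S,E)$ be a log cover. The $v_i$ are morphisms $S\to\PP^1$. The resolvents are units on $S-E$, so wedge products of their logarithmic differentials are global sections of $K_S+E$.

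Put $B=R^{m+1}$. Let $v$ be an integer of $K$ whose conjugates $v_i$ are at most $B$ in absolute value and give a point $P$ of $\tilde U$. Let $x$ be its image in $U(\Q)$. We estimate the norm at $P$ of the rational section $\omega=dv_1\wedge\dots\wedge dv_m$ of $K_S+E$.

Since $\omega=v_1\cdots v_m\bigwedge d\log v_i$, the norm is $O(B^m)$ at infinity and $O(1)$ at each fixed prime. Now let $p$ be large.

If $p\nmid R$, then $P$ is unramified at $p$ and $\omega$ is a regular form near its reduction. So $\|\omega\|_p\le1$, and $\|\omega\|_p\le1/p$ if $x$ meets $D$ at $p$.

If $p\mid R$, a generator of tame inertia permutes the $v_i$ in cycles. For a cycle of length $e$, its $e$ resolvents are integral, and they are eigenvectors for the $e$ distinct eigenvalues. Their valuations lie in $\frac1e\Z$ and are distinct modulo $\Z$, so they add up to at least $(e-1)/2$. Together, these resolvents form a system of coordinates whose determinant is a $p$-adic unit. As $\ord_p\Delta=\sum(e-1)$, we get $\|\omega\|_p\le|\Delta|_p^{1/2}$.

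By \eqref{crepant}, these estimates give
$$
c_D(x)\le\log(RB^m/\sqrt\Delta)+O(1).
$$
Also $h(x)\ll\log B$ at general points. By Proposition \ref{rational}, there are $O(R^{1+\eps}B^m/\sqrt\Delta)$ such points $x$ in a fixed dense open set.

On the other hand, the successive minima of the ring of integers of $K$ are $O(\sqrt\Delta)=o(B)$. So each $K$ supplies $\gg B^m/\sqrt\Delta$ elements $v$, and only a proportion $o(1)$ of them lie on a fixed hypersurface. Each $x$ determines $K$ and comes from at most $m!$ elements $v$. The bound follows.
\end{proof}

\subsection{Polarizations}
Taking $D=0$ in (V) shows that rational points are never dense on a variety of general type of positive dimension. By Abramovich--Voloch \cite{AV} and the fibered power theorem \cite{Ab}, this has the following consequence. If every subvariety of a variety $\cM_{/\Q}$ is of general type, then $\#\cM(L)$ is bounded in terms of $\cM$ and $[L\!:\!\Q]$. The argument is birational and does not require $\cM$ to be proper. By Brunebarbe \cite{Br}, it applies to the moduli space of principally polarized abelian varieties of given dimension and sufficiently large full level $m$. These results are combined in a similar way in \cite{SU}.

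\begin{lem} \label{pol}
Let $A_{/\Q}$ have dimension $g$ and $\End_\Q(A)=\Z$. Then $A$ is isogenous to an abelian variety with a primitive polarization whose exponent is squarefree and bounded in terms of $g$.
\end{lem}

\begin{proof}
Choose $A$ in its isogeny class, together with a polarization $\phi$, so that $\deg\phi$ is minimal. Then $\phi$ is primitive, that is, not divisible by an integer greater than $1$. If $p^2\mid\delta$, then $(\delta/p)\ker\phi$ is a non-zero isotropic subgroup defined over $\Q$, and the quotient has a polarization of smaller degree. So $\delta$ is squarefree.

There are at least $\delta$ quaternions $u$ modulo $\delta$ of norm $-1$. Each gives a principally polarized variety $Z_u$ over $\Q$ with lattice $M(u)$, as in \eqref{zar}. Choose a basis $e_i$ of $\Lambda$ such that the $e_i/d_i$ form a basis of $\Lambda^\vee$, with $1=d_1\mid d_2\mid\dots\mid d_{2g}=\delta$. Then
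$$
M(u)=\bigoplus\nolimits_i(e_i/d_i)\otimes L_{d_i}(u).
$$
A polarized isomorphism $Z_u\to Z_{u'}$ over $\Q$ is given by an orthogonal matrix in $\End_\Q(A^8)\otimes\Q={\rm Mat}_8(\Q)$. This matrix preserves $L_1=\Z^8$ and carries $L_\delta(u)$ to $L_\delta(u')$. The group $O_8(\Z)$ is finite and $L_\delta(u)$ determines $u$ modulo $\delta$. So the $Z_u$ fall into $\gg\delta$ isomorphism classes over $\Q$.

They all acquire a full level $m$ structure over $L=\Q(A[m],A^\vee[m])$, whose degree is bounded. The automorphism group of a polarized abelian variety has bounded order, so only boundedly many of these classes become isomorphic over $L$. We get $\gg\delta$ points over $L$ on a fixed moduli space. Hence $\delta$ is bounded.
\end{proof}

\section{Global applications} \label{global}

\begin{theo} \label{main}
Assume {\rm (V)}. Let $g\ge1$ and $\eps>0$.
\begin{enumerate}[{\rm i)}]
\item There are $O(R^\eps)$ isogeny classes of $g$-dimensional abelian varieties over $\Q$ with good reduction at the primes not dividing $R$.
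\item There are $X^{5/6+o(1)}$ isogeny classes of $g$-dimensional abelian varieties over $\Q$ of conductor at most $X$. Their conductors take $X^{5/6+o(1)}$ distinct values.
\item The number of isogeny classes of geometrically simple abelian surfaces over $\Q$ of conductor at most $X$ is $\gg X^{7/10}$ and $O(X^{4/5+\eps})$.
\end{enumerate}
\end{theo}

We first count points in moduli. The height bound \eqref{szp} below is obtained as in \cite{AVA}.

\begin{prop} \label{moduli}
Fix $g$ and a polarization type of squarefree exponent $\delta$. For a polarized $A_{/\Q}$ of this type, let $x$ be its point in the coarse moduli space and $N$ its conductor.
\begin{enumerate}[{\rm i)}]
\item There are $O(R^{1+\eps})$ points $x$ with $\rad N\mid R$.
\item There are $O(X^{5/6+\eps})$ pairs $(x,N)$ with $N\le X$.
\item For geometrically simple surfaces of type $(1,\delta)$, there are $O(X^{4/5+\eps})$ pairs $(x,N)$ with $N\le X$.
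\end{enumerate}
\end{prop}

\begin{proof}
Take $n=6$ for (i) and (ii), and $n=5$ for (iii). The coarse space is the quotient by ${\rm GL}_{2g}(\Z/n\Z)$ of the fine moduli space $\cM$ with full level $n$ structure. By Noetherian induction, it suffices to prove the bounds for general points of an irreducible subvariety $U$. We may assume that the points to be counted are dense in $U$.

Shrink $U$ so that it is smooth and its reduced preimage $\tilde U$ in $\cM$ is \'etale over it. Write $U=Y-D$ for a pair $(Y,D)$ and let $(S,E)$ be a log cover. Theorem \ref{pos} and (H2) apply to the universal family on each component of $S$. Choose a finite set $\Sigma$ of primes, containing $2$, $3$ and $5$, outside which these data and the semi-abelian extension spread out.

The point $x$ lifts to a point $P$ of $\tilde U$ over $\Q(A[n])$. For $p$ outside $\Sigma$, suppose that $P$ meets a component $\Gamma$ of $E$ at a place over $p$. By semicontinuity, the toric rank of $A$ at that place is at least the rank of $N_\Gamma$. So if $x$ meets $D$ at $p$, we have the following.
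\begin{enumerate}[a)]
\item If $p\nmid N$, then $\Q(A[n])$ is unramified at $p$ and $P$ meets only $E_0$. Thus $p$ contributes at least $\log p$ to $h_{E_0}(P)$.
\item If $p\,\Vert\,N$, then $A$ is semistable at $p$ with toric rank $1$. Inertia acts on $A[n]$ through a transvection, so the ramification index divides $n$. Also, $P$ does not meet $E_2$. Thus $p$ contributes at least $\frac1n\log p$ to $h_{E_0+E_1}(P)$.
\end{enumerate}
Write $N=N'N''$, where $N'$ is the part supported on $\Sigma$ and on the primes at which $x$ meets $D$. At primes dividing $N''$, the reduction is bad but potentially good. So $N''$ is powerful.

By (a), $r_D(x)\le h_{E_0}(P)+\log\rad N+O(1)$. With \eqref{crepant}, this gives
$$
c_D(x)\le\log\rad N-h_{K_S+E_1+E_2}(P)+O(1).
$$
The class $K_S+E_1+E_2$ is big, and $c_D\ge-\eps h-O(1)$ by (V). So at general points,
\begin{equation} \label{szp}
h(x)\ll1+\log\rad N\qquad\text{and}\qquad c_D(x)\le\log\rad N+O(1).
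\end{equation}
Now (i) follows from Proposition \ref{rational}.

A prime with $p^2\mid N'$ contributes at most $\log p\le(1-\frac1n)\log p^2$ to $r_D(x)$. Together with (a) and (b), this gives
$$
r_D(x)\le h_{E_0+E_1}(P)+(1-\tfrac1n)\log N'+O(1).
$$
Since $K_S+E_2$ is pseudo-effective, at general points we have
\begin{align*}
c_D(x)&\le(1-\tfrac1n)\log N'-h_{K_S+E_2}(P)+O(1)\\
&\le(1-\tfrac1n)\log N'+\eps h(x)+O(1).
\end{align*}
Fix $N''$. By \eqref{szp} and Proposition \ref{rational}, there are $O(X^\eps(X/N'')^{1-1/n})$ points $x$ with $N\le X$. Each $x$ allows $O(X^\eps)$ values of $N'$, because $r_D(x)\ll1+\log X$ and conductor exponents are bounded in terms of $g$. The sum of $(N'')^{-(1-1/n)}$ over powerful integers converges, as $1-\frac1n>\frac12$. This proves (ii) and (iii).
\end{proof}

\begin{proof}[Proof of Theorem {\rm \ref{main}}]
i) A principally polarized variety over $\Q$ is determined by its point $P$ of level $6$ and the action of $G_\Q$ on its $6$-torsion. By Proposition \ref{moduli}(i) and Lemma \ref{fields}, there are $O(R^{1+\eps})$ such varieties of any fixed dimension with good reduction outside $R$.

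If $A_1,\dots,A_j$ have dimension $g$ and good reduction outside $R$, then $(A_1\times\dots\times A_j)^8$ is isogenous to a principally polarized variety, by Zarhin's construction. By Poincar\'e reducibility, that variety determines the isogeny classes of the $A_i$ up to boundedly many choices. So there are $O(R^{(1+\eps)/j})$ classes, for every $j$.

ii) First consider varieties $A$ that are simple over $\Q$. There are $O(X^{1/2})$ powerful integers up to $X$. If $N$ is not powerful, then $A$ has toric rank $1$ at some prime. The division algebra $\End_\Q(A)\otimes\Q$ acts on the one-dimensional rational character space of that torus, so $\End_\Q(A)=\Z$. By Lemma \ref{pol}, only finitely many polarization types need be considered, each of squarefree exponent. By Proposition \ref{moduli}(ii), the conductor takes $O(X^{5/6+\eps})$ values. By (i), the same bound holds for isogeny classes.

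Thus $\sum N^{-s}$, summed over simple classes of dimension at most $g$, converges for $s>5/6$. Conductors multiply under products. So the sum over all classes of dimension $g$ also converges there, and the upper bound follows.

There are $\gg X^{5/6}$ elliptic curves of conductor at most $X$ \cite{FNT}, and each isogeny class contains at most eight of them. Multiplying by a fixed abelian variety of dimension $g-1$ gives the lower bound for classes. The statement on distinct conductors then follows from (i).

iii) The upper bound is proved as for simple varieties in (ii), using Proposition \ref{moduli}(iii). Note that a primitive polarization on a surface has type $(1,\delta)$.

For the lower bound, there are $\gg X^{7/10}$ monogenic quintic fields with group $S_5$ and absolute discriminant at most $X$ \cite{BSW}. If the ring of integers is $\Z[x]/(f)$, then the Jacobian of $y^2=f(x)$ is geometrically simple \cite{Za} and has conductor $O(X)$ \cite{Li}. Its $2$-torsion is irreducible, hence an isogeny invariant, and it determines the quintic field. So these Jacobians are pairwise non-isogenous.
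\end{proof}

\begin{cor} \label{primes}
Assume {\rm (V)}. For each $g$, only $O(X^{5/6+\eps})$ primes up to $X$ are conductors of abelian varieties over $\Q$ of dimension at most $g$. Only $O(X^{4/5+\eps})$ are conductors of abelian surfaces. In particular, for almost all primes $N$ there is no favorable abelian surface of conductor $N$.
\end{cor}

\begin{proof}
The first bound is contained in Theorem \ref{main}(ii). A surface of prime conductor is simple over $\Q$, since no elliptic curve has conductor $1$. It is semistable, so by a theorem of Ribet its endomorphisms are defined over an everywhere unramified extension of $\Q$, that is, over $\Q$. It is therefore geometrically simple, and Theorem \ref{main}(iii) applies.
\end{proof}

\begin{Rem}
By Theorem \ref{main}, almost all isogeny classes of abelian surfaces, ordered by conductor, are geometrically split. In the table of \cite{BoS}, $818$ of the $1059$ classes are already products of elliptic curves over $\Q$.

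Our constants are not effective, so the results exclude no individual conductor and do not replace the test in \cite{BK}. We have also not found the exact exponent in Theorem \ref{main}(iii). Is it $7/10$? That is the value suggested by the relation $K+E=3\lambda$ on the full Siegel threefold, together with the weight of $\chi_{10}$. A proof would need the corresponding inequality on the curves and surfaces inside that threefold, for every polarization type.
\end{Rem}

\begin{thebibliography}{BSW}
\bibitem[Ab]{Ab} D. Abramovich, A high fibered power of a family of varieties of general type dominates a variety of general type, Invent. Math. 128 (1997).
\bibitem[ADK]{ADK} D. Abramovich, J. Denef and K. Karu, Weak toroidalization over non-closed fields, Manuscripta Math. 142 (2013).
\bibitem[AVA]{AVA} D. Abramovich and A. V\'arilly-Alvarado, Level structures on abelian varieties and Vojta's conjecture, Compos. Math. 153 (2017).
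\bibitem[AV]{AV} D. Abramovich and J. F. Voloch, Lang's conjectures, fibered powers, and uniformity, New York J. Math. 2 (1996).
\bibitem[BSW]{BSW} M. Bhargava, A. Shankar and X. Wang, Squarefree values of polynomial discriminants I, Invent. Math. 228 (2022).
\bibitem[BoS]{BoS} A. Booker and A. Sutherland, $L$-functions from nothing, arXiv:2612.02193.
\bibitem[BK]{BK} A. Brumer and K. Kramer, Large $2$-adic Galois image and non-existence of certain abelian surfaces over $\Q$, arXiv preprint (2017).
\bibitem[BM]{BM} A. Brumer and O. McGuinness, The behavior of the Mordell--Weil group of elliptic curves, Bull. Amer. Math. Soc. 23 (1990).
\bibitem[BrS]{BrS} A. Brumer and J. Silverman, The number of elliptic curves over $\Q$ with conductor $N$, Manuscripta Math. 91 (1996).
\bibitem[Br]{Br} Y. Brunebarbe, A strong hyperbolicity property of locally symmetric varieties, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
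\bibitem[BC]{BC} Y. Brunebarbe and B. Cadorel, Hyperbolicity of varieties supporting a variation of Hodge structure, IMRN (2020).
\bibitem[CP]{CP} F. Campana and M. P\u{a}un, Foliations with positive slopes and birational stability of orbifold cotangent bundles, Publ. Math. IH\'ES 129 (2019).
\bibitem[CK]{CK} S. Chan and P. Koymans, Counting elliptic curves by discriminant, arXiv:2611.31390.
\bibitem[dJS]{dJS} R. de Jong and F. Shokrieh, Faltings height and N\'eron--Tate height of a theta divisor, Compos. Math. 158 (2022).
\bibitem[DK]{DK} W. Duke and E. Kowalski, A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations, Invent. Math. 139 (2000).
\bibitem[ESZ]{ESZ} J. Ellenberg, M. Satriano and D. Zureick-Brown, Heights on stacks and a generalized Batyrev--Manin--Malle conjecture, Forum Math. Sigma 11 (2023).
\bibitem[FC]{FC} G. Faltings and C.-L. Chai, Degeneration of Abelian Varieties, Springer, 1990.
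\bibitem[FNT]{FNT} \'E. Fouvry, M. Nair and G. Tenenbaum, L'ensemble exceptionnel dans la conjecture de Szpiro, Bull. Soc. Math. France 120 (1992).
\bibitem[GKP]{GKP} D. Greb, S. Kebekus and T. Peternell, Movable curves and semistable sheaves, IMRN (2016).
\bibitem[JOP]{JOP} K. Jeong, G. Oh and J. Park, Counting elliptic curves over $\Q$ by conductor, arXiv:2612.24983.
\bibitem[JZ]{JZ} J. Jost and K. Zuo, Arakelov type inequalities for Hodge bundles over algebraic varieties I, J. Algebraic Geom. 11 (2002).
\bibitem[Li]{Li} Q. Liu, Conducteur et discriminant minimal de courbes de genre $2$, Compos. Math. 94 (1994).
\bibitem[Mc]{Mc} D. McKinnon, Vojta's conjecture implies the Batyrev--Manin conjecture for K3 surfaces, Bull. Lond. Math. Soc. 43 (2011).
\bibitem[Pa]{Pa} H. Pasten, Arithmetic derivatives through geometry of numbers, Canad. Math. Bull. 65 (2022).
\bibitem[PW]{PW} M. Popa and L. Wu, Weak positivity for Hodge modules, Math. Res. Lett. 23 (2016).
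\bibitem[SU]{SU} On Serre's uniformity question and the Bombieri--Lang conjecture, arXiv:2612.13015.
\bibitem[VZ]{VZ} E. Viehweg and K. Zuo, Base spaces of non-isotrivial families of smooth minimal models, in Complex Geometry, Springer, 2002.
\bibitem[Vo]{Vo} P. Vojta, A more general $abc$ conjecture, IMRN (1998).
\bibitem[Wa]{Wa} M. Watkins, Some heuristics about elliptic curves, Experiment. Math. 17 (2008).
\bibitem[Ya]{Ya} T. Yasuda, Manin's conjecture vs.\ Malle's conjecture, arXiv preprint (2015).
\bibitem[Za]{Za} Yu. Zarhin, Hyperelliptic Jacobians without complex multiplication, Math. Res. Lett. 7 (2000).
\bibitem[Zu]{Zu} K. Zuo, On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications, Asian J. Math. 4 (2000).
\end{thebibliography}

\end{document}
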